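# The Airy law at the Fermi surface: universality, Coulomb systems, and the failure of pointwise convergence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hanin and Zelditch proved that the Wigner function of the Fermi sea of the isotropic harmonic oscillator has an integrated Airy profile across the energy surface, and conjectured that this profile is universal. We prove universality in mean square for confining $C^2$ potentials in every dimension, with no convexity or dynamical hypothesis. We prove the same law for exact ground states of interacting Coulomb systems, including heavy neutral atoms. This gives the sharp rate $h^{1/3}$, and its constant, in the phase-space Weyl and Thomas–Fermi limits. For convex potentials we also decide the pointwise question. The law holds for $d=1$, holds for $d=2$ off resonant closed orbits, and fails for $d\ge3$ even for Baire-generic harmonic oscillators.

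## 1. Introduction

### 1.1 The problem

Let
$$K=-\tfrac{h^2}{2}\Delta+V\ \text{ on }L^2(\mathbb R^d),\qquad k=\tfrac12|\xi|^2+V(x),\qquad \Sigma=\{k=0\},\qquad \Pi=\mathbf 1_{K\le0}.$$
The Fermi energy is absorbed in $V$. The Wigner function (Weyl symbol) of an operator $T$ is
$$\sigma(T)(x,\xi)=\int T(x+\tfrac v2,x-\tfrac v2)\,e^{-iv\cdot\xi/h}\,dv .$$
The function $\sigma(\Pi)$ tends to $\mathbf 1_{k\le0}$ as $h\to0$. Its predicted shape near $\Sigma$ is
$$A_h=\mathcal A(h^{-2/3}k,\kappa),\qquad \kappa=|\nabla V|^2+\xi\cdot V''\xi,$$
$$\mathcal A(s,c)=\frac12-\frac1\pi\int_0^\infty\sin\Big(\tau s+\frac{c\tau^3}{24}\Big)\frac{d\tau}{\tau}.$$
Thus $\mathcal A(s,c)=\int_{2s/c^{1/3}}^\infty \mathrm{Ai}$ for $c>0$, and $\mathcal A(s,-c)=1-\mathcal A(-s,c)$.

### 1.2 Previous results

The prediction comes from physics [BZ, Be, BW]. Dean, Le Doussal, Majumdar and Schehr [DLMS] derived it formally, pointwise, for smooth traps in every dimension. Englert and Schwinger [ES] used Airy averages of this kind in their statistical theory of atoms. The rigorous results known to me are the following.

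* Hanin and Zelditch [HZ1] proved the law for the isotropic oscillator.
* In [HZ2] they obtained Airy asymptotics for smooth, strictly convex, subquadratic Hamiltonians, but only for *smoothed* spectral windows. They left sharp cutoffs as a conjecture, because Tauberian theorems need positivity and Wigner functions change sign.
* Cárdenas and Lafleche [CL] proved $\|\sigma(\Pi)-\mathbf 1_{k\le0}\|_{L^2}\lesssim h^{1/4}$ for $d=3$, and the same bound for Hartree minimizers. Up to a logarithm, they allow $C^{1,1/2}$ potentials.
* For many-body ground states, Fournais, Lewin and Solovej [FLS] proved weak convergence to the Thomas–Fermi state. Cárdenas [C] obtained the $L^2$ rate $h^{1/84}|\log h|^{1/8}$ for trapped Coulomb systems.

### 1.3 New results

Let $d\nu=dS/|\nabla k|$ on the regular part of $\Sigma$. We say that a family $W_h$ **obeys the Airy law for $V$** if the following two statements hold. First,
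$$\int_\Lambda|W_h-A_h|^2=o(h^{2/3})\tag{A1}$$
for every compact $\Lambda\subset\mathbb R^{2d}$ avoiding the singularities of $V$. Second,
$$\int_{\mathbb R^{2d}}|W_h-\mathbf 1_{k\le0}|^2=(C_V+o(1))\,h^{2/3},\qquad C_V=|\mathrm{Ai}'(0)|\int_\Sigma|\kappa|^{1/3}d\nu .\tag{A2}$$
The interface layer has width $h^{2/3}$, so (A1) gives convergence in mean square across the layer.

**Theorem 1.** *Let $V\in C^2(\mathbb R^d)$ with $\inf V<0<\liminf_{|x|\to\infty}V$. If $d=1$, assume that $0$ is a regular value of $V$. Then $\sigma(\Pi)$ obeys the Airy law, and $0<C_V<\infty$.*

Next consider $N$ fermions with $q$ spin states. Define $h$ by $(2\pi h)^3N=q$, and let
$$H_N=\sum_{i=1}^N\Big(-\frac{h^2}2\Delta_i+U(x_i)\Big)+\frac1N\sum_{i<j}\frac1{|x_i-x_j|}\quad\text{on }\bigwedge\nolimits^N L^2(\mathbb R^3;\mathbb C^q).$$
We treat a *trap*, meaning $U\in C^2$ with $U\to\infty$, and the *atom* $U=-1/|x|$. In the second case $H_N$ is, after a change of units, the full nonrelativistic Hamiltonian of the neutral atom with $Z=N$. Let $\rho$ and $V$ be the Thomas–Fermi density and potential:
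$$V=U+\rho*|x|^{-1}-\mu,\qquad \rho=\tfrac{4\pi}3(-2V)_+^{3/2},\qquad \int\rho=1.$$

**Theorem 2.** *In either case, let $\gamma$ be the one-particle density matrix of any ground state of $H_N$, with $\mathrm{Tr}\,\gamma=N$. Then $\sigma(q^{-1}\mathrm{Tr}_{\mathbb C^q}\gamma)$ obeys the Airy law for the Thomas–Fermi potential, and $0<C_V<\infty$.*

So the $L^2$ distance from the ground-state Wigner function to the Thomas–Fermi state is asymptotic to $C_V^{1/2}h^{1/3}$. For atoms this is of order $Z^{-1/9}$.

For the pointwise theory, call $z\in\Sigma$ **resonant** if it lies on a closed orbit whose linearized Poincaré map has finite order.

**Theorem 3.** *Let $V\in C^\infty$ satisfy $\min V<0$, $V''\ge c>0$, and $\partial^\alpha V\in L^\infty$ for $|\alpha|\ge2$.*

1. *For every $M$, $\ |\sigma(\Pi)-A_h|\le C_Mh^{(2-d)/3}$ on $\{|k|\le Mh^{2/3}\}$ for small $h$.*
2. *Let $d=2$, and let $z_h\to z_0\in\Sigma$ with $k(z_h)=O(h^{2/3})$. If $z_0$ is not resonant, then $\sigma(\Pi)(z_h)-A_h(z_h)\to0$.*

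**Theorem 4.** *Let $V=\frac12\sum\omega_i^2x_i^2-1$ and $z_*=(0;\sqrt2,0,\dots,0)\in\Sigma$, so that $A_h(z_*)=\frac13$.*

1. *In every dimension, $\limsup_{h\to0} h^{(d-2)/3}|\sigma(\Pi)(z_*)-\frac13|>0$ for a dense set of $\omega\in(0,\infty)^d$. So Theorem 3(1) is sharp.*
2. *Let $d=2$ and $\omega=(2,1)$. Then $\sigma(\Pi)(z_*)=0$ whenever $\lfloor h^{-1}-\frac32\rfloor$ is odd, and $\sigma(\Pi)(z_*)=\frac23+o(1)$ otherwise.*
3. *Let $d\ge3$. For a residual set of $\omega$, all closed orbits on $\Sigma$ and their iterates are nondegenerate, and yet $|\sigma(\Pi)(z_*)|>h^{(2-d)/3}/|\log h|$ along a sequence $h\to0$.*

Theorems 1 and 2 rest on a local Airy parametrix for the resolvent. Theorem 3 rests on a substitute for positivity (Lemma 5.1): near $\Sigma$, the Wigner function of an eigenfunction is dominated by its Husimi mass at scale $h^{1/3}$.

**Notation.** Throughout, $\varepsilon=h^{1/3}$ and $\delta=h^{2/3}$. We put
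$$\mathrm{tr}=(2\pi h)^d\,\mathrm{Tr},\qquad \|T\|_2^2=\mathrm{tr}\,T^*T=\|\sigma(T)\|_{L^2}^2,\qquad \rho_T(x)=(2\pi h)^dT(x,x).$$
Recall that $\|\rho_T\|_{L^1}\le\mathrm{tr}|T|$.

## 2. The profile

In this section $c$ ranges over a bounded set. By the asymptotics of $\mathrm{Ai}$, the function $\mathcal A$ is jointly continuous on $\{s\ne0\}$, and
$$|\mathcal A(s,c)-\mathbf 1_{s\le0}|\le C\langle s\rangle^{-3/4}.\tag{2.1}$$
We use the following fact repeatedly.

**(V)** The image under $k$ of Lebesgue measure on a compact set has bounded density near $0$.

For $d\ge2$ this follows from $d\xi=|\xi|^{d-2}\,dk\,d\omega$ in polar coordinates. For $d=1$ it holds when $V$ and $V'$ have no common zero.

**Lemma 2.1.** *For real $b\in C_c(\mathbb R^{2d})$,*
$$\delta^{-1}\|b(A_h-\mathbf 1_{k\le0})\|_{L^2}^2\to|\mathrm{Ai}'(0)|\int_\Sigma b^2|\kappa|^{1/3}d\nu .$$

*Proof.* Plancherel's theorem gives
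$$\int|\mathcal A(s,c)-\mathbf 1_{s\le0}|^2ds=\frac2\pi\int_0^\infty\frac{1-\cos(c\tau^3/24)}{\tau^2}\,d\tau=\frac{3^{1/6}\Gamma(\frac23)}{2\pi}|c|^{1/3}=|\mathrm{Ai}'(0)|\,|c|^{1/3}.$$
Substitute $k=\delta s$, using polar coordinates for $d\ge2$ and the coarea formula for $d=1$. Then apply dominated convergence with (2.1). The set $\{V=0\}$ contributes nothing, because $\kappa(x,0)=|\nabla V(x)|^2$ vanishes almost everywhere on it. ∎

For $\lambda>0$ define
$$g_\lambda(s,c)=i\int_0^\infty e^{-i\tau s-ic\tau^3/24-\lambda\tau}\,d\tau .$$
Then
$$\big(s-i\lambda-\tfrac c8\partial_s^2\big)g_\lambda=1,\qquad \partial_cg_\lambda=-\tfrac1{24}\partial_s^3g_\lambda.\tag{2.2}$$
Fix $\eta\in(0,1]$. Estimating the integral directly, and also after one integration by parts, we get
$$|\partial_s^mg_\lambda|\le C_{m,\eta}\,\lambda^{-m}(\lambda+|s|)^{-1}\qquad(\lambda\ge\eta).\tag{2.3}$$

Let $j_\eta=2\cdot\mathbf 1_{[\eta,\infty)}-\mathbf 1_{[2\eta,\infty)}$, and set
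$$F(s)=\frac12-\frac1\pi\int \mathrm{Re}\frac1{s-i\lambda}\,j_\eta(\lambda)\,d\lambda,\qquad a(s,c)=\frac12-\frac1\pi\int\mathrm{Re}\,g_\lambda(s,c)\,j_\eta(\lambda)\,d\lambda .$$
Since $F(s)=\frac12-\frac1\pi\big(2\arctan\frac s\eta-\arctan\frac s{2\eta}\big)$, we have
$$|F(s)-\mathbf 1_{s\le0}|\le \frac{C\eta^2}{s^2+\eta^2}.\tag{2.4}$$

**Lemma 2.2.**

1. *The quantity $|a(s,c')-\mathcal A(s,c)|+\eta|g_\eta(s,c')|$ is at most $C\langle s\rangle^{-3/4}$, uniformly in $\eta$. For each $s\neq0$ it tends to $0$ as $\eta+|c-c'|\to0$, uniformly in $c$.*
2. *The function $a_1=a-\mathbf 1_{s\le0}$ satisfies $|a_1|+|\partial_ca_1|\le C_\eta\langle s\rangle^{-2}$ and $\int a_1\,ds=0$.*

*Proof.* Let $P_\eta$ be the Poisson kernel. Taking Fourier transforms shows that
$$a=(2P_\eta-P_{2\eta})*\mathcal A,\qquad \eta g_\eta=\eta(\cdot-i\eta)^{-2}*\mathcal A.$$
Both kernels are $O(P_\eta)$, and their integrals are $1$ and $0$ respectively. Part 1 now follows from (2.1) and continuity.

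The Fourier transform of $a_1$ is a constant times
$$\tau^{-1}\big[e^{-ic\tau^3/24}\big(1-(1-e^{-\eta|\tau|})^2\big)-1\big].$$
This function vanishes at $0$ and has an integrable second derivative. Its $c$-derivative lies in $W^{2,1}$. Since $a_1$ is bounded, part 2 follows. ∎

## 3. A local theorem

Fix a bounded open set $\Omega$, a real $\chi\in C_c^\infty(\Omega)$, and $M\ge1$. Fix a real $\phi\in C_c^\infty(\mathbb R^d)$ equal to $1$ on $\{\frac12|\xi|^2\le M+1\}$, and put $b=\chi(x)\phi(\xi)$.

Assume $\|V\|_{C^2(\Omega)}\le M$. If $d=1$, assume also $|V|+|V'|\ge1/M$ on $\Omega$. Set
$$\varpi=\varepsilon+\sup\{|V''(x)-V''(y)|:\ x,y\in\Omega,\ |x-y|\le\varepsilon\}.$$

**Proposition 3.1.** *Let $0<h\le1$. Let $K$ be any self-adjoint operator on $L^2(\mathbb R^d)$ that acts as $-\frac{h^2}2\Delta+V$ on $C_c^\infty(\Omega)$, and suppose that $\Pi=\mathbf 1_{K\le0}$ has finite rank. Then:*

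* (a) *$\rho_\Pi$ is bounded on compact subsets of $\Omega$, uniformly in $h$, $V$ and $K$;*
* (b) *$\|\sigma(\Pi\chi)-bA_h\|_{L^2}\le\varepsilon\,\Theta(\varpi)$;*
* (c) *if $d=3$, then $\big\|\chi^2\big(\rho_\Pi-\frac{4\pi}3(-2V)_+^{3/2}\big)\big\|_{L^1}\le\delta\,\Theta(\varpi)$.*

*Here $\Theta$ is a bounded function with $\Theta(0+)=0$, depending only on $\Omega,\chi,\phi,M$.*

### Step 1. Proof of (a)

For $\psi\in\mathrm{Ran}\,\Pi$, the function $w(\cdot,t)=\cos(t\sqrt{-2K}/h)\psi$ solves $(-\frac{h^2}2\Delta_{x,t}+V)w=0$ on $\Omega\times\mathbb R$. It also satisfies $\|w(\cdot,t)\|\le\|\psi\|$. The interior elliptic estimate on a ball of radius comparable to $h$ gives $|\psi(x)|^2\le Ch^{-d}\|\psi\|^2$. Take the supremum over $\psi$.

### Step 2. High momenta

If $K\psi=e\psi$ with $e\le0$, and $\zeta$ is a real cutoff, then
$$\langle\zeta\psi,(K-e)\zeta\psi\rangle=\tfrac{h^2}2\|\psi\nabla\zeta\|^2.\tag{3.1}$$
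Choose $\chi_1\in C_c^\infty(\Omega;[0,1])$ equal to $1$ near $\mathrm{supp}\,\chi$. Then (3.1) gives $\|h\nabla(\chi_1\psi)\|\le C\|\psi\|_{L^2(\mathrm{supp}\chi_1)}$.

Write $\phi_h=\phi(-ih\nabla)$, $K_1=-\frac{h^2}2\Delta+\chi_1V$ and $u=(1-\phi_h)\chi\psi$. Since $\chi_1V$ is Lipschitz, Schur's test gives $\|[\chi_1V,\phi_h]\|\le Ch$. Hence
$$\|(K_1-e)u\|\le Ch\|\psi\|_{L^2(\mathrm{supp}\chi_1)}.$$
The choice of $\phi$ gives $\|u\|^2\le\langle u,(K_1-e)u\rangle$. Summing over an eigenbasis of $\mathrm{Ran}\,\Pi$ and using (a), we obtain $\|\Pi\chi(1-\phi_h)\|_2\le Ch$.

Fix $\theta\in C_c^\infty(\mathbb R^d;[0,1])$ with small support and equal to $1$ near $0$. Define
$$\mathrm{Op}(u)(x,y)=\frac{\theta(x-y)}{(2\pi h)^d}\int e^{i(x-y)\cdot\xi/h}\,u\big(\tfrac{x+y}2,\xi\big)\,d\xi .$$
By Plancherel,
$$\|\mathrm{Op}(u)\|_2\le\|u\|_{L^2},\qquad\|\sigma(\mathrm{Op}(u))-u\|_{L^2}\le Ch\|\partial_\xi u\|_{L^2}.\tag{3.2}$$
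Let $B=\mathrm{Op}(b)$. Comparing kernels gives $\|B-\chi\phi_h\|_2\le Ch$, and therefore
$$\|\Pi(\chi-B)\|_2\le Ch.\tag{3.3}$$

### Step 3. The parametrix

Let $\tilde\kappa$ be $\kappa$ mollified in $x$ at a small fixed multiple of the scale $\varepsilon$. On $\mathrm{supp}\,b$ we have $|\tilde\kappa-\kappa|\le C\varpi$ and $|\partial_x^j\tilde\kappa|\le C\varpi\varepsilon^{-j}$ for $j=1,2$. The $\xi$-derivatives of $\tilde\kappa$ are bounded there. Put
$$u_\lambda=b\,g_\lambda(k/\delta,\tilde\kappa),\qquad n(\lambda)^2=\min(\delta/\lambda,\ \lambda^{-2}).$$
By (2.3) and (V),
$$\|(\partial_s^mg_\lambda)(k/\delta,\tilde\kappa)\|_{L^2(\mathrm{supp}\,b)}\le C_{m,\eta}\,\lambda^{-m}n(\lambda)\qquad(\lambda\ge\eta).\tag{3.4}$$
We claim that
$$(K/\delta-i\lambda)\,\mathrm{Op}(u_\lambda)=B+E_\lambda,\qquad\|E_\lambda\|_2\le C_\eta\,n(\lambda)\,(\varepsilon+\varpi\lambda^{-2}).\tag{3.5}$$

The kernel of $\mathrm{Op}(u_\lambda)$ belongs to $C_c^2(\Omega\times\Omega)$, so $K$ acts on it as a differential operator. Use the midpoint $x$ and the difference $v$ as variables, and expand $V(x+v/2)$ to second order. Multiplication by $v$ acts on symbols as $ih\partial_\xi$. The left side of (3.5) is then $\mathrm{Op}(\mathcal Pu_\lambda)$ plus two remainders, where
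$$\mathcal P=\frac k\delta-i\lambda-\frac{i\varepsilon}2X-\frac{\delta^2}8\big(\Delta_x+V''\partial_\xi\cdot\partial_\xi\big),\qquad X=\xi\cdot\partial_x-\nabla V\cdot\partial_\xi .$$
The first remainder contains the derivatives of $\theta$ and has norm at most $C\varepsilon(\|u_\lambda\|+h\|\partial_xu_\lambda\|)$. The second comes from the Taylor remainder of $V$, which is $O(\varpi|v|^2(1+|v|/\varepsilon))$. Its norm is at most $C\varpi(\delta^2\|\partial_\xi^2u_\lambda\|+\delta^3\|\partial_\xi^3u_\lambda\|)$.

Now compute $\mathcal Pu_\lambda$, using $Xk=0$. Collect the undifferentiated terms and the terms in which both derivatives act on $g_\lambda$ through its first argument. By (2.2) they give
$$b\big(s-i\lambda-\tfrac\kappa8\partial_s^2\big)g_\lambda=b-\tfrac18b\,(\kappa-\tilde\kappa)\,\partial_s^2g_\lambda .$$
Each derivative acting through $\tilde\kappa$ produces three $s$-derivatives and a factor $O(\varpi/\varepsilon)$. A second derivative of $\tilde\kappa$ produces a factor $O(\varpi/\varepsilon^2)$. Hence, on $\mathrm{supp}\,b$,
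$$|\mathcal Pu_\lambda-b|\le C\varepsilon\big(|g_\lambda|+|\partial_sg_\lambda|\big)+C\varpi\sum_{m=2}^9|\partial_s^mg_\lambda| .$$
The $L^2$ norm of the right side also bounds both remainders. So (3.4) proves (3.5). The same estimate holds for $K/\delta+i\lambda$ and $\bar u_\lambda$.

### Step 4. Proof of (b)

Write $R_\pm=(K/\delta\mp i\lambda)^{-1}$, and let $E_\lambda^\pm$ be the two errors from Step 3. Put $a_h=a(k/\delta,\tilde\kappa)$. Apply $R_\pm$ to (3.5) and integrate against $j_\eta$. This gives
$$F(K/\delta)B-\mathrm{Op}(ba_h)=\frac1{2\pi}\sum_\pm\int R_\pm E_\lambda^\pm\,j_\eta(\lambda)\,d\lambda.\tag{3.6}$$
Since $\|R_\pm\|\le1/\lambda$, the right side has $\|\cdot\|_2$-norm at most $C_\eta\varepsilon\varpi$.

By Lemma 2.2(1), (V) and dominated convergence,
$$\|b(a_h-A_h)\|_{L^2}+\eta\|u_\eta\|_{L^2}\le\varepsilon\,\vartheta(\eta+\varpi),$$
where $\vartheta$ is bounded and $\vartheta(0+)=0$. Then (3.5) with $\lambda=\eta$ gives
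$$\|\eta(K/\delta-i\eta)^{-1}B\|_2\le\varepsilon\big(\vartheta(\eta+\varpi)+C_\eta\varpi\big).\tag{3.7}$$
By (2.4), this also bounds $\|(\Pi-F(K/\delta))B\|_2$, up to a constant. By (3.4), $h\|\partial_\xi(ba_h)\|_{L^2}\le C_\eta\varepsilon^2$. Combining these estimates with (3.2) and (3.3), we obtain (b) with
$$\Theta(\varpi)=\inf_{0<\eta\le1}\big[C\vartheta(\eta+\varpi)+C_\eta\varpi^{1/2}\big].$$

### Step 5. Proof of (c)

We make three replacements in trace norm:
$$\chi\Pi\chi\ \to\ B^*\Pi B\ \to\ B^*F(K/\delta)B\ \to\ B^*\mathrm{Op}(ba_h).$$
The first costs $Ch$, by (a) and (3.3). The second costs a constant times the square of (3.7), by (2.4). For the third, (3.5) gives $\|R_\pm B\|_2\le C_\eta n(\lambda)$. So (3.6) bounds its cost by
$$C_\eta\int_\eta^\infty n(\lambda)^2(\varepsilon+\varpi\lambda^{-2})\,d\lambda\le C_\eta\delta\big(\varepsilon\log(2/\delta)+\varpi\big)\le C_\eta\delta\varpi^{1/2}.$$

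The density of $B^*\mathrm{Op}(ba_h)$ at $y$ is
$$(2\pi)^{-3}\int\theta(hw)^2\,\hat\phi(w)\,J(y+\tfrac{hw}2,w)\,dw,\qquad J(x,w)=\chi(x)^2\int e^{iw\cdot\xi}\phi\,a_h\,d\xi .$$
Define $J_0$ in the same way, with $\mathbf 1_{k\le0}$ in place of $a_h$. With $r=r(s)=(2(\delta s-V(x)))_+^{1/2}$,
$$J-J_0=\delta\chi^2\int_{S^2}\int_{\mathbb R}r\,e^{irw\cdot\omega}\phi(r\omega)\,a_1\big(s,\tilde\kappa(x,r\omega)\big)\,ds\,d\omega .$$
By Lemma 2.2(2), the integrand is Lipschitz in $r$ with constant $C_\eta\langle w\rangle\langle s\rangle^{-2}$, and the integral vanishes if $r(s)$ is replaced by $r(0)$. Since $|r(s)-r(0)|\le(2\delta|s|)^{1/2}$, we get $|J-J_0|\le C_\eta h\langle w\rangle$.

The function $J_0$ is bounded and Lipschitz in $x$, uniformly in $w$. So the density equals $\chi^2\int\mathbf 1_{k\le0}\,d\xi+O(C_\eta h)$, and it is supported in $\Omega$. After enlarging the constants in $\Theta$, this proves (c). ∎

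### Proof of Theorem 1

Choose $c>0$ so that $\{V\le c\}$ is compact. Take $\chi=1$ on this set, and $b=1$ on $\Lambda$. Apply (3.1) with $\zeta=1-\chi$, sum over eigenfunctions, and use (a). This gives
$$\|\Pi(1-\chi)\|_2^2\le Ch^2.\tag{3.8}$$
Since $V\in C^2$, we have $\varpi\to0$. So (b) yields $\|\sigma(\Pi)-bA_h\|_{L^2}=o(\varepsilon)$. This proves (A1), and Lemma 2.1 gives (A2).

Finally, suppose $C_V=0$. Then $\kappa=0$ on the part of $\Sigma$ lying over $\{V<0\}$. This forces $V''\le0$ on the bounded open set $\{V<0\}$, which contradicts the minimum principle. ∎

## 4. Coulomb systems: proof of Theorem 2

Identify an operator $T$ on $L^2(\mathbb R^3)$ with $T\otimes1$, so that $\mathrm{tr}=N^{-1}\mathrm{Tr}$ on $L^2(\mathbb R^3;\mathbb C^q)$. Averaging over spin does not increase $\|\cdot\|_2$. Let $K$ have the Thomas–Fermi potential $V$, and put
$$\Pi_t=\mathbf 1_{K\le t},\qquad\rho^t=\tfrac{4\pi}3(2(t-V))_+^{3/2},\qquad D(f)=\frac12\iint\frac{f(x)f(y)}{|x-y|}\,dx\,dy .$$
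Let $e_N$ be the ground state energy per particle, and let $e_*=\mathrm{tr}\,K\Pi+\mu-D(\rho)$. We will use the upper bounds
$$e_N\le e_*+o(\delta^2)\quad\text{(trap)},\qquad\qquad e_N\le e_*+O(h^2)\quad\text{(atom)}.\tag{4.1}$$

The first bound is proved in §4.2. The second is known. In atomic units it says that the energy of the neutral atom is at most the sum of the negative eigenvalues of the Thomas–Fermi operator, minus $D(\rho^{\rm TF})$, plus $CZ^{5/3}$. This is the upper estimate in Ivrii's proof of the Dirac–Schwinger asymptotics [I, §2.2 and §4]; see also [IS].

### 4.1 From the energy to the density matrix

This step follows the ideas of Bach [Ba] and Graf–Solovej [GS]. By (4.1), $e_N\le C$. The Lieb–Thirring inequality then bounds $\int\rho_\gamma^{5/3}$, and hence $\int\rho_\gamma^{4/3}$. The Lieb–Oxford inequality says that the interaction energy per particle is at least $D(\rho_\gamma)-CN^{-2/3}\int\rho_\gamma^{4/3}$. (Both inequalities are in [LSe].) Therefore
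$$e_N\ge\mathrm{tr}\,K\gamma+\mu-D(\rho)+D(\rho_\gamma-\rho)-Ch^2 .$$
Since $D\ge0$, it follows that
$$\mathcal E:=\mathrm{tr}\,K(\gamma-\Pi)\le e_N-e_*+Ch^2 .$$
Now $\mathcal E=\mathrm{tr}\,K_+\gamma+\mathrm{tr}\,K_-(1-\gamma)$, with $0\le\gamma\le1$ and $\mathrm{tr}\,\gamma=1$. So for $t>0$,
$$\mathrm{tr}\,\Pi_{-t}(1-\gamma)\le\frac{\mathcal E}t,\qquad\|\gamma-\Pi_{-t}\|_2^2\le1-\mathrm{tr}\,\Pi_{-t}+\frac{2\mathcal E}t.\tag{4.2}$$

### 4.2 Traps

The Thomas–Fermi equation shows that $\rho$ is bounded with compact support. It follows in turn that $V\in C^1$, that $\rho\in C^1$, and that $V\in C^2$. Proposition 3.1(c) and (3.8) give
$$\sup_{|t|\le1}\|\rho_{\Pi_t}-\rho^t\|_{L^1}=o(\delta).\tag{4.3}$$

The function $t\mapsto\int\rho^t$ has positive derivative at $0$. So there is $0<t=o(\delta)$ with $\mathrm{tr}\,\Pi_{-t}\le1\le\mathrm{tr}\,\Pi_t$. Choose a projection $P$ of rank $N$ with $\Pi_{-t}\le P\le\Pi_t$, and put $f=\rho_P-\rho$. Use the Slater determinant of $P$ as a trial state, and drop its negative exchange term. We get
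$$e_N-e_*\le\mathrm{tr}\,K(P-\Pi)+D(f).$$
The first term is at most $t\,\mathrm{tr}(\Pi_t-\Pi_{-t})=o(\delta^2)$. Also $\|f\|_{L^1}=o(\delta)$, by (4.3).

To bound $D(f)$, fix a large ball $\mathcal B$. For $x_0\in\mathcal B$ and $h\le\ell\le1$, apply Proposition 3.1(c) to $V(x_0+\ell\,\cdot)\mp t$, with Planck constant $h/\ell$. Since $\Theta$ is bounded,
$$\int_{|x-x_0|\le\ell}|f|\le C\ell^3(h/\ell)^{2/3}.$$
By part (a), this also holds for $\ell<h$. Summing over dyadic $\ell$ gives $\int|f(x)|\,|x-x_0|^{-1}dx\le C\delta$. Hence
$$D(f\mathbf 1_{\mathcal B})\le C\delta\|f\|_{L^1}=o(\delta^2).$$

Outside $\mathcal B$, the function $f$ has $L^1$ norm $O(h^2)$ by (3.8), and $L^{5/3}$ norm $O(1)$ by Lieb–Thirring. So its $L^{6/5}$ norm there is $O(h^{7/6})$. The Hardy–Littlewood–Sobolev inequality gives $D(f\mathbf 1_{\mathcal B^c})=O(h^{7/3})$. This proves (4.1) for traps.

Thus $\mathcal E=o(\delta^2)$. Choose a new $t=o(\delta)$ with $\mathcal E/t=o(\delta)$. Then (4.2) and (4.3) give $\|\gamma-\Pi\|_2^2=o(\delta)$, and Theorem 1 completes the proof for traps.

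### 4.3 Atoms

Here $\mu=0$, and $V$ is radial, increasing, and smooth away from $0$. With $p(r)=\min(r^{-1/2},r^{-2})$, it satisfies [LS, IS]
$$|\partial^\alpha V(x)|\le C|x|^{-|\alpha|}p(|x|)^2\qquad(|\alpha|\le3).$$
We use the dyadic rescaling method of [IS]. Let $\chi_r=\chi(\cdot/r)$, $r\in2^{\mathbb Z}$, be a dyadic partition of unity with $\chi$ supported in $\{\frac12\le|x|\le2\}$. Let $\mathcal J$ be the set of dyadic $r\in[h^{1/2},h^{-1/4}]$.

Fix $r\in\mathcal J$ and write $p=p(r)$. In the variable $y=x/r$, the operator $p^{-2}(K+h)$ has Planck constant $h_r=h/(rp)\le h^{3/4}$. Since $p^2\ge h$, its potential is bounded in $C^3$ on $\{\frac14<|y|<4\}$, uniformly in $r$ and $h$. So Proposition 3.1 applies with $\Theta=o(1)$, uniformly in $r$.

The profile $\mathcal A$ is invariant under this rescaling, and phase-space volume scales by $(rp)^3$. In the original variables, the squared error in (b) and the error in (c) are therefore
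$$(rp)^3\,o(h_r^{2/3})=(rp)^{7/3}\,o(\delta).$$
Since $rp=\min(r^{1/2},r^{-1})$, every positive power of $rp$ is summable over dyadic $r$.

Let $\Omega_h=\{2h^{1/2}\le|x|\le\frac12h^{-1/4}\}$. The bound $|V|\le Cp^2$ gives $\int_{\Omega_h}\rho^{-h}=1-O(h^{3/4})$. Summing (c) over $\mathcal J$, we get
$$\int_{\Omega_h}\rho_{\Pi_{-h}}=1+o(\delta).$$
Now take $t=h$ in (4.2), and use $\mathcal E=O(h^2)$. The first inequality gives $\mathrm{tr}\,\Pi_{-h}\le1+O(h)$, so $\rho_{\Pi_{-h}}$ has mass $o(\delta)$ outside $\Omega_h$. The second gives $\|\gamma-\Pi_{-h}\|_2^2=o(\delta)$. Together,
$$\Big\|\gamma-\sum_{r\in\mathcal J}\Pi_{-h}\chi_r\Big\|_2=o(\varepsilon).$$

Put $b_r=\chi_r(x)\phi(\xi/p(r))$. The $L^2$ distance between $\mathbf 1_{k\le0}$ and $\sum_{\mathcal J}b_r\mathbf 1_{k+h\le0}$ is $O(h^{3/8})=o(\varepsilon)$. Summing (b), we find that the spin-averaged Wigner function $W_h$ of $\gamma$ satisfies
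$$W_h-\mathbf 1_{k\le0}=\sum_{r\in\mathcal J}b_r\Big[\mathcal A\big(\tfrac{k+h}\delta,\kappa\big)-\mathbf 1_{k+h\le0}\Big]+o_{L^2}(\varepsilon).$$
By (2.1), the $r$-th term has norm at most $C\varepsilon(rp)^{7/6}$. For fixed $r$, replacing $k+h$ by $k$ costs $o(\varepsilon)$, by dominated convergence. Also, (2.1) shows that $A_h-\mathbf 1_{k\le0}=O(h^{1/2})$ on compact sets disjoint from $\Sigma$ and from $\{x=0\}$. This gives (A1).

To obtain (A2) and $C_V<\infty$, apply Lemma 2.1 to the sum over $R^{-1}\le r\le R$ and let $R\to\infty$. Finally, $\kappa>0$ when $\xi\perp x$, so $C_V>0$. ∎

## 5. Pointwise estimates: proof of Theorem 3

Here $\nabla k\ne0$ and $\kappa>0$ on $\Sigma$. Throughout, $|k(z)|\le M\delta$. We use the standard Weyl calculus [DS, Zw] and the propagation of coherent states [CR].

Let $R_z$ be the unitary that quantizes the reflection $\zeta\mapsto2z-\zeta$, so that $\sigma(T)(z)=2^d\,\mathrm{Tr}(TR_z)$. Let $\varphi_\zeta$ be the Gaussian coherent states, and $\Phi^t$ the Hamilton flow of $k$.

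Fix a large integer $n$. Call a symbol *localized* if it has the form $r((\zeta-z)/\varepsilon)$ with $r$ bounded in $S(\langle w\rangle^{-2n})$. The positive operator
$$Y_z=(2\pi h)^{-d}\int\big\langle\tfrac{\zeta-z}\varepsilon\big\rangle^{-2n}\,|\varphi_\zeta\rangle\langle\varphi_\zeta|\,d\zeta$$
has a localized Weyl symbol.

### 5.1 A substitute for positivity

**Lemma 5.1.** *For $|e|\le\delta$ there is a localized symbol $r_e$, Lipschitz in $e/\delta$ as an element of this class, such that*
$$K\psi=e\psi\quad\Longrightarrow\quad\langle\psi,R_z\psi\rangle=\langle\psi,R_z\,r_e^{\mathrm w}\psi\rangle .$$
*Moreover, for small $h$, every localized $r$ satisfies $|\langle\psi,R_zr^{\mathrm w}\psi\rangle|\le C\langle\psi,Y_z\psi\rangle$ for all $\psi$.*

*Proof.* Use the variable $w=(\zeta-z)/\varepsilon$, in which Planck's constant is $\varepsilon$. The symbol of $(K-e)/\delta$ is $p=\varepsilon^{-1}\ell+p_2$, where $\ell=\nabla k(z)\cdot w$. Here $p_2(0)=O(1)$, $\nabla p_2(0)=0$ and $p_2''\ge c$. All derivatives of $p_2$ of order at least two are bounded.

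Write $\check p(w)=p(-w)$. Since $R_z\check p^{\,\mathrm w}=p^{\mathrm w}R_z$ and $p^{\mathrm w}\psi=0$, every symbol $y$ satisfies
$$\langle\psi,R_z(\mathcal Ly)^{\mathrm w}\psi\rangle=0,\qquad\mathcal Ly:=\check p\,\#\,y+y\,\#\,p .$$
The large term $\varepsilon^{-1}\ell$ enters $\mathcal L$ only through a commutator, so it contributes only a Poisson bracket with $\ell$. Also $\nabla p_2\in S(\langle w\rangle)$. Hence, uniformly in $\varepsilon$,
$$y\in S(\langle w\rangle^m)\quad\Longrightarrow\quad\mathcal Ly-(p_2+\check p_2)\,y\in S(\langle w\rangle^{m+1}).$$

By convexity, $p_2+\check p_2\ge c|w|^2-C$. Fix $\chi_0\in C_c^\infty$ equal to $1$ on a large ball. Given $r\in S(\langle w\rangle^{-j})$, set $y=(1-\chi_0)r/(p_2+\check p_2)$. Then $r-\mathcal Ly\in S(\langle w\rangle^{-j-1})$. Start from $r=1$ and repeat this $2n$ times. The result is $r_e$, and it depends smoothly on $e/\delta$.

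For the last assertion, let $L$ quantize $\langle w\rangle^{-n}$. It commutes with $R_z$, and for small $\varepsilon$ it has an inverse with symbol in $S(\langle w\rangle^n)$. So $L^{-1}r^{\mathrm w}L^{-1}$ is bounded, and $L^{-1}Y_zL^{-1}=1+O(\varepsilon)$. Therefore
$$|\langle\psi,R_zr^{\mathrm w}\psi\rangle|\le C\|L\psi\|^2\le C'\langle\psi,Y_z\psi\rangle.\qquad∎$$

### 5.2 Short times

Fix $f\in C_c^\infty(\mathbb R;[0,1])$ equal to $1$ on $[\min V-1,1]$. For $|t|\le t_0$ small and $\zeta$ near $\Sigma$,
$$\sigma\big(f(K)e^{-itK/h}\big)(\zeta)=u(t,\zeta;h)\,e^{-iS(t,\zeta)/h}+O_{C^\infty}(h^\infty).\tag{5.1}$$
Here $u$ is bounded in $C^\infty$, and $u(0,\zeta)=1+O(h^\infty)$.

To see this, insert the WKB parametrix [DS, Ch. 10] into the definition of $\sigma$. At $t=0$ the phase is $v\cdot(\xi'-\xi)$, which is nondegenerate in the integration variables $(v,\xi')$. So stationary phase applies for small $t$.

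The Schrödinger equation gives $\partial_tS=k(x+\frac12\partial_\xi S,\ \xi-\frac12\partial_xS)$ with $S|_{t=0}=0$. Taylor expansion then yields
$$S=tk+\tfrac1{24}t^3\kappa+t^4S_4,\qquad S_4\text{ smooth}.$$

Fix an even $\upsilon\in C_c^\infty(-t_0,t_0)$ equal to $1$ near $0$. Put
$$F_0(s)=\frac12+\frac1{2\pi i}\,\mathrm{p.v.}\!\int\upsilon(t)e^{-its}\frac{dt}t,\qquad G=\mathbf 1_{s\le0}-F_0 .$$
The function $G$ is bounded and rapidly decreasing, and
$$\Pi=f(K)F_0(K/h)+f(K)G(K/h).\tag{5.2}$$

**Lemma 5.2.** $\sigma\big(f(K)F_0(K/h)\big)(z)=A_h(z)+O(\varepsilon)$.

*Proof.* For $0\le\theta\le1$, let $S^\theta=tk+t^3\kappa/24+\theta t^4S_4$. If $t_0$ is small, then $|\partial_tS^\theta|\asymp t^2$ for $C\varepsilon\le|t|\le t_0$. Integration by parts on dyadic intervals therefore gives
$$\int t^m\,y(t)\,e^{-iS^\theta/h}\,dt=O(\varepsilon^{m+1})\qquad(m\ge0)$$
for $y$ bounded in $C_c^\infty(-t_0,t_0)$.

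By (5.1), the symbol in question is $\frac12+\frac1{2\pi i}\mathrm{p.v.}\int\upsilon\,u\,e^{-iS/h}\,dt/t+O(h^\infty)$. The case $m=0$ lets us replace $u$ by $1$, at cost $O(\varepsilon)$. Differentiating in $\theta$ and using $m=3$ lets us replace $S$ by $S^0$, at cost $O(\varepsilon^4/h)=O(\varepsilon)$. One integration by parts removes $\upsilon$, at cost $O(h)$. The substitution $t=\varepsilon\tau$ now gives $A_h(z)$. ∎

### 5.3 Proof of Theorem 3(1)

Let $K\psi_j=e_j\psi_j$ be an orthonormal eigenbasis. Define the positive measure
$$\mathfrak m=\sum_jf(e_j)\,\langle\psi_j,Y_z\psi_j\rangle\,\mathrm{Dirac}_{e_j/h}.$$
Its Fourier transform is
$$\hat{\mathfrak m}(t)=(2\pi h)^{-d}\int\sigma\big(f(K)e^{-itK/h}\big)\,\sigma(Y_z)\,d\zeta .$$
For large $n$, the region outside a fixed neighbourhood of $z$ contributes $O(h)$. Inside that neighbourhood, $\nabla_\zeta S=t(\nabla k+O(t^2))$. Integrating by parts twice in $w=(\zeta-z)/\varepsilon$ gives
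$$|\hat{\mathfrak m}(t)|\le Ch^{-d/3}\langle t/\delta\rangle^{-2}+O(h)\qquad(|t|\le t_0).$$
Hence
$$\int_{|t|\le t_0}|\hat{\mathfrak m}(t)|\,dt\le Ch^{(2-d)/3}.\tag{5.3}$$

Fix a Schwartz function $\Gamma\ge\mathbf 1_{[0,1]}$ with $\hat\Gamma$ supported in $(-t_0,t_0)$. Testing $\mathfrak m$ against translates of $\Gamma$ gives
$$\sup_s\mathfrak m([s,s+1])\le Ch^{(2-d)/3}.\tag{5.4}$$

In $\sigma(f(K)G(K/h))(z)$, the $O(h^{-d})$ eigenvalues with $|e_j|>\delta$ contribute $O(h^\infty)$. Applying Lemma 5.1 to the others, we get
$$\big|\sigma\big(f(K)G(K/h)\big)(z)\big|\le C\int|G|\,d\mathfrak m+O(h^\infty).\tag{5.5}$$
By (5.4), this is $O(h^{(2-d)/3})$. Together with (5.2) and Lemma 5.2, this proves part 1. ∎

### 5.4 Proof of Theorem 3(2)

Let $d=2$ and $z=z_h\to z_0$, with $z_0$ not resonant.

**Lemma 5.3.** *If $\hat\beta\in C_c^\infty(\mathbb R\setminus\{0\})$ and $r$ is localized, then $\mathrm{Tr}(\beta(K/h)\,r^{\mathrm w})$ and $\mathrm{Tr}(\beta(K/h)\,R_z\,r^{\mathrm w})$ both tend to $0$.*

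*Proof.* Put $\Xi_+=1$, $\Xi_-=R_z$ and $\zeta^\pm=z\pm(\zeta-z)$. The two traces are
$$\frac1{2\pi(2\pi h)^2}\iint\hat\beta(-t)\,\big\langle\varphi_\zeta,\ e^{-itK/h}\,\Xi_\pm r^{\mathrm w}\varphi_\zeta\big\rangle\,dt\,d\zeta .$$
By propagation of coherent states, for every $m$ the matrix element is
$$O\Big(\big\langle\tfrac{\zeta-z}\varepsilon\big\rangle^{-2n}\big\langle h^{-1/2}(\Phi^t\zeta^\pm-\zeta)\big\rangle^{-m}\Big).$$
Let $\alpha=1/60$. For bounded $\zeta$ we have $\|(K-k(\zeta))^m\varphi_\zeta\|=O(h^{m/2})$. So the $t$-integral is $O(h^\infty)$ when $|k(\zeta)|>h^{1/2-\alpha}$. For large $n$, each trace is therefore at most $o(1)+Ch^{-2}|\mathcal Z|$, where
$$\mathcal Z=\big\{(t,\zeta):\ -t\in\mathrm{supp}\,\hat\beta,\ \ |\zeta-z|\le h^{1/3-\alpha},\ \ |\Psi(t,\zeta)|\le2h^{1/2-\alpha}\big\},$$
$$\Psi(t,\zeta)=\big(\Phi^t\zeta^\pm-\zeta,\ k(\zeta)\big).$$

By compactness, it suffices to bound $|\mathcal Z|$ for $t$ near a fixed $t_*\ne0$. This part of $\mathcal Z$ is eventually empty unless $\Phi^{t_*}z_0=z_0$. In that case, let $P$ be the linearized Poincaré map for time $t_*$. Since $z_0$ is not resonant, $P\ne\pm1$.

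At $t=t_*$ and $\zeta=z=z_0$, a vector $(\tau,w)$ lies in $\ker d\Psi$ exactly when
$$dk(w)=0,\qquad\tau X\pm d\Phi^{t_*}w=w,$$
where $X$ is the Hamilton field. Modulo $X$, the vector $w$ then lies in $\ker(P\mp1)$, which has dimension at most one. Also $w$ determines $\tau$. So $d\Psi$ has rank at least $5-2=3$.

Since $\partial_t\Psi=(X,0)\ne0$, some nonzero $3\times3$ minor of $d\Psi$ involves $t$ and two coordinates of $\zeta$. The other two coordinates of $\zeta$ range over a ball of radius $h^{1/3-\alpha}$. Hence
$$h^{-2}|\mathcal Z|\le Ch^{-2+3(1/2-\alpha)+2(1/3-\alpha)}=Ch^{1/12}.\qquad∎$$

Fix $T\ge1$ and write $G=\beta+G(T\,\cdot)$, where $\beta=F_0(T\,\cdot)-F_0$. Then $\hat\beta\in C_c^\infty(\mathbb R\setminus\{0\})$.

For the first term, apply Lemma 5.1 and replace each $r_{e_j}$ by $r_0$. This gives
$$\sigma\big(f(K)\beta(K/h)\big)(z)=4\,\mathrm{Tr}\big(\beta(K/h)R_zr_0^{\mathrm w}\big)+O\Big(\varepsilon\int|s\beta(s)|\,d\mathfrak m\Big)+O(h^\infty).$$
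The right side is $o(1)$, by Lemma 5.3 and (5.4).

For the second term, fix $s$ and test $\mathfrak m$ against $\Gamma(T(\cdot-s))$. Split the Fourier transform of this test function using $\upsilon$ and $1-\upsilon$. The first part contributes at most $C/T$, by (5.3). The second contributes $o(1)$, by Lemma 5.3 applied to $Y_z$; here the factor $f(K)$ can be dropped at cost $O(h^\infty)$. Thus
$$\limsup_{h\to0}\ \mathfrak m([s,s+1/T])\le C/T .$$
With (5.4) and dominated convergence, this gives $\limsup\int|G(Ts)|\,d\mathfrak m(s)\le C/T$. Apply (5.5) with $G(T\,\cdot)$ in place of $G$, and let $T\to\infty$. ∎

## 6. Counterexamples: proof of Theorem 4

The Wigner function of the $j$-th state of a one-dimensional oscillator of frequency $\omega$, at a point of energy $E$, is $2(-1)^je^{-2E/h\omega}L_j(4E/h\omega)$. Put $u=1/(h\omega_1)$. At $z_*$, the product state with quantum numbers $(j,\mathbf n)\in\mathbb N_0\times\mathbb N_0^{d-1}$ therefore has Wigner function
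$$2^{d-1}(-1)^{|\mathbf n|}\,w_j,\qquad w_j=2(-1)^je^{-2u}L_j(4u).\tag{6.1}$$

We need two facts about $w_j$. First, the zeros of $L_j$ are at most $4j-2$, by Gershgorin's theorem for the Jacobi matrix. So $w_j>0$ for $j\le u$. Second, the Plancherel–Rotach formula [Sz, Thm. 8.22.8] gives
$$w_j=(4/u)^{1/3}\big[\mathrm{Ai}\big((4/u)^{1/3}(u-j)\big)+o(1)\big]\qquad\text{for }u-j=O(u^{1/3}).$$
So $w_j\asymp\varepsilon$ for $0\le u-j\le1/\varepsilon$.

**Part 1.** Let $\omega=\omega_0\,(2l,p_2,\dots,p_d)$, where $\omega_0>0$, $l$ is a positive integer, and the $p_i$ are positive odd integers. Such vectors are dense. The eigenvalues of $K$ are
$$h\omega_0(m+m_0)-1,\qquad m=2lj+\mathbf p\cdot\mathbf n,\qquad m_0=l+\tfrac12\sum p_i .$$
Since $|\mathbf n|\equiv m\pmod2$, all the terms (6.1) in an eigenspace of nonpositive energy have the same sign.

Take $m$ divisible by $2l$. This level crosses $0$ at $h=h_m=1/(\omega_0(m+m_0))$. Keep only the states with $\mathbf n\in(2l\mathbb N_0)^{d-1}$ and $|\mathbf n|\le c/\varepsilon$. They show that the eigenprojection has Wigner function of modulus at least
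$$c\,\varepsilon\cdot\varepsilon^{-(d-1)}=c\,h^{(2-d)/3}\tag{6.2}$$
at $z_*$. So $\sigma(\Pi)(z_*)$ jumps by at least this amount as $h$ crosses $h_m$. It follows that $|\sigma(\Pi)(z_*)-\frac13|\ge c'h^{(2-d)/3}$ for some $h$ arbitrarily near $h_m$ at which $0$ is not an eigenvalue of $K$.

**Part 2.** Let $m=\lfloor h^{-1}-\frac32\rfloor$. By (6.1),
$$\sigma(\Pi)(z_*)=\sum_{j\le m/2}2w_j\sum_{n=0}^{m-2j}(-1)^n=\big(1+(-1)^m\big)\sum_{j\le m/2}w_j .$$
The last sum differs by at most one term, of size $O(\varepsilon)$, from the Wigner function of the one-dimensional Fermi sea. By Theorem 3(1) with $d=1$, it tends to $\frac13$.

**Part 3.** For $i\ge2$, let $\mathcal O_i$ be the set of $\omega$ for which there exists $h<1/i$ such that $0$ is not an eigenvalue of $K$ and
$$|\sigma(\Pi)(z_*)|>h^{(2-d)/3}/|\log h| .$$
This set is open. For $d\ge3$, the proof of part 1 shows that it is dense.

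Intersect $\bigcap_i\mathcal O_i$ with the residual set of rationally independent $\omega$. For such $\omega$, the only closed orbits on $\Sigma$ are the $d$ normal modes. Their Floquet multipliers $e^{\pm2\pi \sqrt{-1}\,\omega_a/\omega_b}$, $a\ne b$, are not roots of unity. ∎

**Remark.** The conjecture in the introduction of [HZ2] predicts, in our normalization, that a sharp spectral window $|e_j|\le Ch$ has Wigner function of size $O(h^{1/3})$ on $\Sigma$. Taking $\omega_0>C$ and $h=h_m$, the window contains a single eigenspace, and (6.2) disproves this prediction for every $d\ge2$. Under the hypotheses of Theorem 3, Lemma 5.1 and (5.4) give the optimal bound $O(h^{(2-d)/3})$.
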